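\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\V}{\mathbf V}
\newcommand{\HH}{\mathbf H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Bin}{Bin}

\begin{document}

\title[An exact degree condition for Hamiltonian cycles]{An exact minimum degree condition for Hamiltonian cycles in $k$-uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

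\begin{abstract}
For all $1\le d\le k-2$, we prove a minimum $d$-degree condition without error term that forces a tight Hamiltonian cycle in a large $k$-uniform hypergraph. The bound is an explicit polynomial in the number $n$ of vertices. It is best possible if $k-d$ is odd and $n-d$ is even, and also if $k-d$ is even and $k-d+1$ divides $n-d$. This is the analogue, for all other degree types, of the codegree condition conjectured by Katona and Kierstead. The proof includes a stability theorem, which describes the non-Hamiltonian hypergraphs of almost extremal minimum degree.
\end{abstract}

\maketitle

\section{Introduction}

By Dirac's theorem~\cite{Dirac}, a graph with $n\ge3$ vertices and minimum degree at least $n/2$ is Hamiltonian. Two cliques sharing a vertex show that this bound cannot be lowered at all. Much of the work on spanning structures in hypergraphs has been guided by the wish for an equally precise theorem.

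The edges of a \emph{$k$-graph} $H=(V,E)$ are $k$-subsets of $V$, and we call the other $k$-subsets \emph{non-edges}. The \emph{minimum $d$-degree} $\delta_d(H)$ is the smallest number of edges containing a $d$-set. A (tight) \emph{walk} is a sequence of vertices in which any $k$ consecutive ones form an edge. Its \emph{ends} are its first and last $(k-1)$-tuples, and it is a \emph{path} if no vertex is repeated. A (tight) \emph{Hamiltonian cycle} is a cyclic ordering of $V$ in which any $k$ consecutive vertices form an edge.

Katona and Kierstead~\cite{KK} conjectured that $\delta_{k-1}(H)>(n-k+1)/2$ forces a Hamiltonian cycle. R\"odl, Ruci\'nski, and Szemer\'edi proved this asymptotically~\cite{RRS06,RRS08}, and exactly for $k=3$ and large $n$~\cite{RRS11}. A proof for all $k$ and large $n$ has been announced by Lang, Letzter, Ranganathan, and Sanhueza-Matamala (see~\cite{LWZZ}). Sch\"ulke~\cite{Sch} strengthened the asymptotic result for $k=3$ to a P\'osa-type condition, and Zhang~\cite{Zhang} found a Chv\'atal-type condition for all $k$. The questions closing~\cite{Sch} concern larger uniformity, vertex degrees, and the removal of the error term. We treat these three aspects together for the underlying minimum degree problem.

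Put $r=k-d$, and call an integer $s$ \emph{central} if it equals $\lfloor\frac{r+1}2\rfloor$ or $\lceil\frac{r+1}2\rceil$. For a central $s$ we always write
\[
\ell=r+1-s,\qquad p=\frac s{r+1},\qquad q=\frac\ell{r+1}.
\]
The distribution $\Bin(r,p)$ has exactly two modes, $s-1$ and $s$. Each has probability
\[
\beta=\binom{r+1}sp^sq^\ell ,
\]
which does not depend on the choice of $s$. Han and Zhao~\cite{HZ} constructed non-Hamiltonian $k$-graphs with $\delta_d(H)=(1-\beta-o(1))\binom nr$. Lang and Sanhueza-Matamala~\cite[Conjecture~11.2]{LSM} conjectured that they are asymptotically optimal, and the following cases appear in the literature.

\begin{theorem}
Let $\alpha>0$ and let $n$ be large. Every $n$-vertex $k$-graph with $\delta_d(H)\ge(1-\beta+\alpha)\binom nr$ has a Hamiltonian cycle if $r=1$~\cite{RRS08}, if $r=2$~\cite{RRRSS,PRRS,LSM}, if $r=3$~\cite{LSV}, or if $r$ is odd and $d\ge2\beta r$~\cite{LWZZ}.
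\end{theorem}

We know of no published exact result with $d\le k-2$. To state ours, define the polynomial
\[
\tau(N)=\binom{pN-1}{s-1}\binom{qN}\ell=\binom{pN}s\binom{qN-1}{\ell-1}.
\]
It does not depend on the choice of $s$ either, and $\tau(N)=(\beta+o(1))\binom Nr$.

\begin{theorem}[Main result]\label{main}
For $1\le d\le k-2$ there is an $n_0$ such that every $k$-graph $H$ on $n\ge n_0$ vertices with
\begin{equation}\label{degree}
\delta_d(H)>\binom{n-d}{k-d}-\tau(n-d)
\end{equation}
has a tight Hamiltonian cycle. If $p(n-d)$ is an integer, then there is a non-Hamiltonian $k$-graph on $n$ vertices for which the two sides of~\eqref{degree} are equal.
\end{theorem}

The integrality condition says that $n-d$ is even if $r$ is odd, and that $r+1$ divides $n-d$ if $r$ is even. For instance, for large $m$ the largest minimum vertex degree of a non-Hamiltonian $4$-graph on $2m+1$ vertices is exactly $\binom{2m}3-(m-1)\binom m2$. For $d=k-1$, condition~\eqref{degree} would be that of Katona and Kierstead. The asymptotic conjecture from~\cite{LSM} is a consequence of Theorem~\ref{main}.

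For the lower bound we add a vertex of full degree, as in~\cite{KK}, to the construction from~\cite{HZ}. A set or tuple has \emph{type} $h$ with respect to a set $X$ if exactly $h$ of its entries lie in $X$.

\begin{example}\label{example}
Let $N=n-d$ be large with $pN$ an integer. Put $i=\lfloor p(d-1)\rfloor$ and $j=s+i$, so that $|j-pk|<1$. Partition the vertices into $X$, $Y$, and $\{z\}$, where $|X|=pN+i$ and $|Y|=qN+d-1-i$. The non-edges of $H$ are the $k$-subsets of $X\cup Y$ of type $j$.

A $d$-subset of $X\cup Y$ of type $i$ or $i+1$ lies in exactly $\tau(N)$ non-edges. Every other $d$-set lies in fewer, since $s-1$ and $s$ are the only modes of $\Bin(r,p)$. Along a path in $H-z$ the type of the edges changes by at most one in each step. Hence it is always at least $j+1$ or always at most $j-1$. Along a spanning path, however, the average type would be $pk+O(1/n)$. So $H$ has no Hamiltonian cycle.
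\end{example}

For the other values of $n$, rounding $|X|$ shows that~\eqref{degree} is optimal up to $O(n^{r-1})$. From now on, $k$ and $d$ are fixed and $r\ge2$.

\subsection*{Organisation}
Section~\ref{sec:overview} reduces Theorem~\ref{main} to a stability theorem and an extremal case. Sections~\ref{sec:sep}--\ref{sec:abs} prove the former, and Sections~\ref{sec:bridges} and~\ref{sec:count} treat the latter. Section~\ref{sec:conc} lists what remains open.

\section{Overview and Final Proof}\label{sec:overview}

We distinguish whether or not $H$ resembles Example~\ref{example}.

\begin{dfn}
An $n$-vertex $k$-graph is \emph{$\eps$-extremal} if there are a central $s$, a vertex set $X$ with $\big||X|-pn\big|\le\eps n$, and an integer $j$ with $|j-pk|\le1$ such that at most $\eps n^k$ edges have type $j$.
\end{dfn}

\begin{theorem}[Stability]\label{stability}
For every $\eps>0$ there are $\alpha>0$ and $n_0$ such that every $k$-graph on $n\ge n_0$ vertices with $\delta_d(H)\ge(1-\beta-\alpha)\binom nr$ is Hamiltonian or $\eps$-extremal.
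\end{theorem}

As in~\cite{RRRSS,LSM}, we choose a component in the link of every $d$-set and join these components. Lin, Wang, Zhang, and Zhou~\cite{LWZZ} showed that Harper's isoperimetric theorem~\cite{Harper} is relevant to this step. We prove an isoperimetric statement about two neighbouring links and determine its equality cases (Lemma~\ref{sep}). It controls both the connectivity and the fractional matchings. Since equality cases are easier to use than approximate ones, we work in the ultraproduct setting of Elek and Szegedy~\cite{ES}. The cycle is then built by the absorption method~\cite{RRS06}.

\begin{prop}[Extremal Case]\label{extremal}
There are $\eps>0$ and $n_0$ such that every $\eps$-extremal $k$-graph on $n\ge n_0$ vertices satisfying~\eqref{degree} is Hamiltonian.
\end{prop}

As in~\cite{RRS11}, we look for two disjoint \emph{bridges} leading from the edges of type $j-1$ to those of type $j+1$. The difficulty for $d\le k-2$ is that~\eqref{degree} says nothing about individual $(k-1)$-sets, so there may be many edges of type $j$ that are not bridges. We show that such edges are outweighed by the non-edges they force, on average over a suitable family of $d$-sets. For $d=1$ there is also a space obstruction, which needs a separate count.

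\begin{proof}[Proof of Theorem~\ref{main}]
Take $\eps$ from Proposition~\ref{extremal} and then $\alpha$ from Theorem~\ref{stability}. For large $n$, condition~\eqref{degree} implies $\delta_d(H)\ge(1-\beta-\alpha)\binom nr$, so one of the two results yields a Hamiltonian cycle. Example~\ref{example} gives the second assertion.
\end{proof}

\section{Separation Lemma}\label{sec:sep}

Let $\V$ be an ultraproduct of finite sets of growing size. Ultraproducts of subsets are called \emph{internal}. Each power $\V^h$ carries the Loeb measure $\mu$, which extends the limit of the normalised counting measures. We use the following standard facts (see~\cite{ES}). Fubini's theorem holds, measurable sets can be approximated from inside by internal sets, and a countable cover of an internal set by internal sets has a finite subcover. Sections of sets and functions are denoted by subscripts. Identities between measurable objects are meant up to null sets.

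Let $I=(0,1)$ and let $\Omega=\V^i\times I^{r-i}$ for some $i$. A measurable function $f\colon\Omega\to\{-1,0,1\}$ is a \emph{separator} if $|f(x)-f(y)|\le1$ whenever $x$ and $y$ differ in one coordinate. We put $m(f)=\mu(f=0)$. Two separators $f,g$ are \emph{adjacent} if $|f-g|\le1$.

Given a central $s$ and sets $X_1,\dots,X_r$ of measure $p$ in the factors of $\Omega$, let $|x|$ count the indices $i$ with $x_i\in X_i$. We call
\[
F(x)=\sgn(|x|-s+1),\qquad G(x)=\sgn(|x|-s)
\]
a \emph{standard pair}. Note that $m(F)=m(G)=\beta$. Each of the two functions depends on every coordinate and determines the other one.

\begin{lemma}[Separation Lemma]\label{sep}
If $f$ and $g$ are adjacent separators with $m(f),m(g)\le\beta$ and $\E f\ge0\ge\E g$, then $(f,g)$ is a standard pair. In particular, no separator satisfies both $m(f)\le\beta$ and $\E f=0$.
\end{lemma}

We first record two properties of binomial distributions.

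\begin{fact}\label{binomial}
Let $Z\sim\Bin(h,\pi)$ with $0\le h\le r$ and $0<\pi<1$.
\begin{enumerate}
\item[(a)] A mode of $Z$ has probability at least $\beta$. Equality requires $h=r$ and $\pi=s/(r+1)$ for a central $s$.
\item[(b)] If $i-1$ is a mode, then $\PP(Z<i)>\PP(Z>i)$. If $i+1$ is a mode, the reverse inequality holds.
\end{enumerate}
\end{fact}

\begin{proof}
(a) Let $h=r$. For $\frac i{r+1}\le\pi\le\frac{i+1}{r+1}$ the integer $i$ is a mode, and $\PP(Z=i)$ is strictly log-concave in $\pi$. So the minimum can only be attained at points $\pi=\frac i{r+1}$. The values $a_i$ at these points satisfy
\[
\frac{a_{i+1}}{a_i}=\frac{(1+1/i)^i}{(1+1/(r-i))^{r-i}},
\]
where zeroth powers are $1$. Hence they are smallest exactly for central $i$. Adding a trial never increases the largest point probability, and it strictly decreases it if the mode was unique. As $\Bin(r-1,p)$ has a unique mode, this settles $h<r$.

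(b) By symmetry we only treat the first assertion, and we may assume $i\le h$. Put $\Delta_t=\PP(Z=i+t)-\PP(Z=i-t)$, so that $\Delta_1<0$. Where they are defined, the ratios $\varrho_t=\PP(Z=i+t)/\PP(Z=i-t)$ satisfy
\[
\frac{\varrho_{t+1}}{\varrho_t}=\frac{(h-i)(h-i+1)-t(t+1)}{i(i+1)-t(t+1)}\cdot\frac{\pi^2}{(1-\pi)^2}.
\]
If $2i\ge h$, this is non-increasing in $t$, so $\Delta_t\le0$ for all $t\ge1$. Otherwise it is increasing, so $\Delta_t$ changes sign once, from negative to positive. Then $\sum_{t\ge1}t\Delta_t=h\pi-i<0$ implies $\sum_{t\ge1}\Delta_t<0$.
\end{proof}

To \emph{sort} a function in one coordinate means to replace it, on every line in that direction, by its increasing rearrangement on $I$. Sorting preserves the distribution and all inequalities of the form $f\le g+c$. Hence it preserves separators and adjacency. After sorting all coordinates we obtain a (weakly) increasing function on $I^r$. A bounded sequence of increasing functions converges along any ultrafilter both pointwise and in $L^1$, since such functions are approximately determined by their values on a fine grid.

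The reduction to weighted cubes below is in the spirit of~\cite{Harper} and of the localisation method of Lov\'asz and Simonovits~\cite{LS}.

\begin{proof}[Proof of Lemma~\ref{sep}]
Call a pair of adjacent separators on $I^r$ \emph{admissible} if $\E f\ge0\ge\E g$, and let its \emph{cost} be $\max\{m(f),m(g)\}$. The minimum cost $\beta_0$ is attained by an increasing pair. Standard pairs are admissible by Fact~\ref{binomial}(b), so $\beta_0\le\beta$.

If some admissible pairs of the form $(f,f)$ have cost $\beta_0$, we call these pairs \emph{optimal} and put $\Psi=(\E f,m(f))$. Otherwise we call all admissible pairs of cost $\beta_0$ optimal and put $\Psi=(m(f),m(g))$. In this second case $m(f)\le\beta_0$ implies $\E f\ne0$.

We shall deform an optimal pair into pairs of adjacent separators $(f\circ\varphi,g\circ\varphi)$ whose distribution depends continuously on a parameter. In both cases the definitions give the following rules.
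\begin{enumerate}
\item[(D1)] Along a curve on which $\Psi$ is constant, the pair stays optimal.
\item[(D2)] If the distribution depends affinely on a parameter from a convex set, then the value of $\Psi$ at an optimal pair is not an interior point of the range of $\Psi$.
\end{enumerate}

\subsection*{First Step}
Take an increasing optimal pair and a coordinate $i$. Let $\Psi(u)$ be the value of $\Psi$ on the section $x_i=u$, so that $\Psi$ is the mean of $\Psi(u)$. Mixing the distribution of $x_i$ with finitely many point masses is a deformation. By (D2), $\Psi$ is not interior to the convex hull of the points $\Psi(u)$. So almost all of them lie on a line through $\Psi$.

If $\Psi$ lies on the segment between $\Psi(u)$ and $\Psi(u')$, then by (D1) we may replace the distribution of $x_i$ by the corresponding distribution on $\{u,u'\}$. Doing so for every $i$ yields an increasing optimal pair on $\{0,1\}^r$, with independent coordinates of some biases $p_1,\dots,p_r$.

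\subsection*{Second Step}
We show that every such pair on the cube is standard. Call coordinate $i$ \emph{frozen} if $p_i\in\{0,1\}$, and consider two unfrozen coordinates, say $1$ and $2$. Let $\Pi$ be the set of distributions $\pi$ on $\{0,1\}^2$ with $\sqrt{\pi_{00}}+\sqrt{\pi_{11}}\le1$.

For $\pi\in\Pi$ there are $a_1,a_2\in[0,1]$ with $a_1a_2=\pi_{11}$ and $(1-a_1)(1-a_2)=\pi_{00}$. Hence $\pi$ is the distribution of a map $\varphi\colon I^2\to\{0,1\}^2$ with $|\varphi(u)|=\one_{u_1<a_1}+\one_{u_2<a_2}$. The sections of an increasing separator at $01$ and $10$ are adjacent, so composing with $\varphi$ gives separators again. Thus $\Pi$ parametrises a deformation, and $\Psi$ is an affine function of $\pi$.

If this function has rank at most one, we move $(p_1,p_2)$ along a level curve of a multilinear polynomial to the boundary of the unit square. This freezes a coordinate.

Suppose that the rank is two. By (D2), no interior point of $\Pi$ is optimal. By the Cauchy--Schwarz inequality, this forces $p_1=p_2$. By the same inequality, the distributions in the plane
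\[
\frac{\pi_{00}}{1-p_1}+\frac{\pi_{11}}{p_1}=1
\]
lie in $\Pi$. Near our product distribution they are interior points unless $\pi_{11}=p_1^2$. By (D2), $\Psi$ is constant on a line in this plane through our distribution. By (D1), $\pi_{11}$ and $\pi_{00}$ must be constant on this line. So the pair stays optimal if we replace the section at $10$ by the one at $01$, or conversely.

We apply these replacements according to a sorting network, and start again whenever a coordinate can be frozen. We end with an increasing optimal pair that depends only on the sum $Z$ of $h\le r$ coordinates of equal bias. By Fact~\ref{binomial}(b), $f=-1$ at a mode of $Z$ would give $\E f<0$, and $g=1$ at a mode would give $\E g>0$. So $f\ge0\ge g$ at every mode, and one of the two functions vanishes there.

Fact~\ref{binomial}(a) now gives $\beta_0=\beta$ and $Z\sim\Bin(r,p)$ for a central $s$. Each of $f$ and $g$ vanishes at one of the two modes and nowhere else, so the pair is standard. In particular, $f\ne g$, and all admissible pairs of cost $\beta$ are optimal. Moreover, no coordinate was ever frozen. Hence the original biases were all equal to $p$, and the final pair records the original values along a maximal chain of the cube. This chain can be chosen freely, so the original pair was standard.

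\subsection*{Third Step}
We show by downward induction on $i$ that an increasing optimal pair is standard if its first $i$ coordinates have two-point distributions. Suppose that this holds for $i$, and apply the First Step to coordinate $i$ of a pair with $i-1$ such coordinates. A standard pair depends on every coordinate, so $\Psi(u)\ne\Psi$ for all $u$. If $\Psi(u)$ and $\Psi(u')$ lie on the line on opposite sides of $\Psi$, then the sections at $u$ and $u'$ are the two sections of an increasing standard pair. Since $r\ge2$, either section determines $s$ and the other section. So only these two sections occur, and their weights are determined by $\Psi$. This completes the induction.

\subsection*{Fourth Step}
It remains to show that $(f,g)$ is standard if sorting one coordinate makes it standard. Write points as $(y,u)$, where $u$ is that coordinate. Put $h(y,1,u)=f(y,u)$ and $h(y,0,u)=g(y,u)$, and for $y'=(y,b)$ let $|y'|=|y|+b$.

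If $|y'|\in\{s-1,s\}$, then $h(y',\cdot)$ takes two values, the larger one on a set $X(y')$ of measure $p$. Otherwise $h(y',\cdot)$ is constant. Let $y'$ and $y''$ differ in one coordinate, with $|y'|=s$ and $|y''|=s-1$. Then $h(y',\cdot)=1$ on $X(y')$ and $h(y'',\cdot)=-1$ outside $X(y'')$, so $X(y')=X(y'')$. Two consecutive levels of $\{0,1\}^r$ form a connected graph in which every direction occurs. Therefore $X(y')$ is the same set for almost all $y'$.
\end{proof}

The Separation Lemma also restricts fractional vertex covers. For a function $w$ on $\V$ and a tuple $x$, write $w(x)=\sum_iw(x_i)$.

\begin{lemma}[Fractional Covers]\label{cover}
For every $\eps>0$ there is a $\delta>0$ with the following property. Let $f$ be a separator on $\V^r$ with $m(f)\le\beta$ and $\E f>0$. Let $w\colon\V\to[0,k]$ satisfy $\E w\le1+\delta$, and let $w(x)\ge r+1-\delta$ for almost all $x$ with $f(x)=1$. Then there are a central $s$ and a set $X$ of measure $p$ with
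\[
\|w-\one_X/p\|_1\le\eps\qquad\text{and}\qquad\|f-F\|_1\le\eps,
\]
where $F$ is defined by $X_1=\dots=X_r=X$.
\end{lemma}

\begin{proof}
We first prove an exact statement. Let $f$ be an increasing separator on $I^r$ with $m(f)\le\beta$ and $\E f\ge0$. Let $w_1,\dots,w_r\ge0$ be bounded and increasing with mean $1$, and let $\sum_iw_i(x_i)\ge r+1$ wherever $f(x)=1$. We claim that $f=F$ and $w_i=\one_{X_i}/p$ for a standard pair $(F,G)$.

Suppose first that the space is a cube with biases $p_i\in(0,1)$. Frozen coordinates may be treated as irrelevant coordinates of bias $1/2$. Write $w_i=1+c_i(x_i-p_i)$, where $0\le c_ip_i\le1$, and put $\Gamma(x)=\sum_{x_i=0}c_ip_i$. If $f(x)=1$, then
\[
\sum_{x_i=1}c_i(1-p_i)\ge1+\Gamma(x).
\]
Let every such $x$ send the amount $\mu(x)c_i(1-p_i)/(1+\Gamma(x))$ to its lower neighbour in direction $i$. In total, $x$ sends at least $\mu(x)$. From a direction $i$ with $c_i>0$, a point $y$ receives at most
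\[
\frac{\mu(y)c_ip_i}{1+\Gamma(y)-c_ip_i}\le\frac{\mu(y)c_ip_i}{\Gamma(y)},
\]
so in total it receives at most $\mu(y)$. Only points with $f(y)\ge0$ receive anything. By induction on $t$ we obtain
\[
\mu(f=1,\ |x|=t)\le\mu(f=0,\ |x|<t).
\]
Hence the separators $f_t=\min\{f,\sgn(|x|-t)\}$ satisfy $m(f_t)\le m(f)\le\beta$. Consecutive ones are adjacent, $f_{-1}=f$, and $f_{r+1}=-1$. By Lemma~\ref{sep}, some pair $(f_t,f_{t+1})$ is standard. Thus all $p_i$ equal $p$, and $f\ge F$.

Averaging $\sum_ic_i(x_i-p)\ge1$ over the level $|x|=s$ gives $\sum_ic_ip\ge r$. So $w_i=x_i/p$ for all $i$. It follows that $f=1$ exactly for $|x|\ge s$, and $m(f)\le\beta$ gives $f=F$.

The general case follows by the downward induction of the Third Step, now with $\Psi(u)=(w_i(u),m(f_u))$. By Lemma~\ref{sep}, $\E f$ stays positive under deformations that keep $m(f)\le\beta$. If the points $\Psi(u)$ were not almost all on a line, some two-point distribution would give $\E w_i=1$ and $m(f)<\beta$, contrary to the induction hypothesis. So they lie on a line, and we conclude as before.

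Now take a sequence of counterexamples to the lemma with $\delta\to0$. Sort $f$ and $w$, pass to the limit, and add a constant to make the mean of $w$ equal to $1$. The exact statement shows that this constant is $0$. It also shows that along a subsequence $\|w-\one_X/p\|_1\to0$ for suitable sets $X$, and $\mu(f=1)\to\mu(F=1)$. Up to measure $o(1)$, the set $\{f=1\}$ is then contained in $\{|x|\ge s\}$, and so equal to it. Hence $f$ vanishes on all but $o(1)$ of the level $s-1$. As $m(f)\le\beta$, we get $\|f-F\|_1\to0$, a contradiction.
\end{proof}

\section{Main Component}\label{sec:comp}

Suppose that Theorem~\ref{stability} fails for some $\eps$. Then there is a sequence of $n$-vertex $k$-graphs $H_n$ with $\delta_d(H_n)\ge(1-\beta-o(1))\binom nr$ that are neither Hamiltonian nor $\eps$-extremal. Let $\HH\subseteq\V^k$ be the ultraproduct of their sets of ordered edges. Every $S\in\V^d$ with distinct entries has $\mu(\HH_S)\ge1-\beta$. The phrase ``almost all $n$'' refers to the ultrafilter.

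Call $C\subseteq\HH$ \emph{closed} if almost every line in a coordinate direction meets $C$ or $\HH\setminus C$ in a null set. Equivalently, $f=\one_C-\one_{\HH\setminus C}$ becomes a separator on $\V^k$ after it is set to zero on a null set. The closed sets form a $\sigma$-algebra on $\HH$. We write $\partial C=\{x\in\V^{k-1}:\mu(C_x)>0\}$.

\begin{lemma}[Main Component]\label{component}
There are a symmetric closed set $C$ of positive measure and a $\gamma>0$ such that the following hold.
\begin{enumerate}
\item[(i)] The only closed subsets of $C$ are $\varnothing$ and $C$.
\item[(ii)] If $w\colon\V\to[0,k]$ has essential infimum $0$ and $w(e)\ge k$ for almost all $e\in C$, then $\E w>1+\gamma$.
\item[(iii)] Every $v\in\V$ satisfies $\mu(\HH_v\cap\partial C)>0$.
\end{enumerate}
\end{lemma}

For a closed set $C$ with separator $f$, almost all $S\in\V^d$ have $m(f_S)\le\beta$, and hence $\E f_S\ne0$. Put $\cD(C)=\{S\in\V^d:\E f_S>0\}$.

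\begin{claim}\label{hom}
The map $\cD$ respects complements and countable unions.
\end{claim}

\begin{proof}
Let $Z_S$ be the set of all $x\in\HH_S$ with $\mu(\HH_{Sx_1\dots x_i})\ge1-\beta$ for every $i<r$. It has positive measure by averaging. For almost all $S$ and $x\in Z_S$, consider the separators
\[
y\mapsto f(S,x_1,\dots,x_i,y_{i+1},\dots,y_r),\qquad 0\le i\le r.
\]
They satisfy $m\le\beta$, and consecutive ones are adjacent. For $i\ge1$ they do not depend on $y_1$. By Lemma~\ref{sep}, their means all have the same sign. So $S\in\cD(C)$ if and only if $(S,x)\in C$. As $Z_S$ does not depend on $C$, the claim follows.
\end{proof}

Call $T\in\V^{d-1}$ a \emph{boundary tuple} of $C$ if $X=\cD(C)_T$ satisfies $0<\mu(X)<1$. For almost every boundary tuple there is a central $s$ with
\begin{equation}\label{boundary}
\mu(X)=p\qquad\text{and}\qquad f_T(x)=\sgn(|x|-s)\ \text{ on }\V^{r+1},
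\end{equation}
where $|x|$ is the type with respect to $X$. Indeed, $(f_{Tu},f_{Tv})$ is standard for almost all $u\in X$ and $v\notin X$. Hence $f_T(x)=\sgn(\sum_{i=0}^r\one_{X_i}(x_i)-s)$ for some sets $X_i$ with $X_0=X$. The zero set of $f_T$ is symmetric, so each $X_i$ is $X$ or its complement. If the complement occurred, interchanging two entries could change the sum from $s$ to $s\pm2$, since $r\ge2$. This proves~\eqref{boundary}.

\begin{claim}\label{sym}
Let $C$ be closed, and let $C^\circ$ be the intersection of its images $C^\sigma$ under all permutations of the coordinates. Then $\cD(C^\circ)=\cD(C)$.
\end{claim}

\begin{proof}
It suffices to show that $\cD(C^\sigma)=\cD(C)$ for all closed $C$ and all transpositions $\sigma=(i\,k)$. This is clear for $i>d$, and otherwise we may assume $i=d$. Fix $T\in\V^{d-1}$. If $T$ is a boundary tuple of $C$ or $C^\sigma$, then $C_T=C^\sigma_T$ by~\eqref{boundary}. If not, both $\cD(C)_T$ and $\cD(C^\sigma)_T$ are determined by the sign of $\E f_T$.
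\end{proof}

Let $C$ be symmetric and closed. A \emph{split} of $C$ is a pair $(X,j)$ such that, for a central $s$, we have $\mu(X)=p$, $s\le j\le s+d-1$, and
\[
f(e)=\sgn(|e|-j)\qquad\text{whenever }j-s\le|e|\le j+\ell .
\]
We always write $Y$ for the complement of $X$.

\begin{claim}\label{split}
Let $C$ be symmetric and closed. For almost every boundary tuple $T$ there is a $j$ such that $(\cD(C)_T,j)$ is a split of $C$.
\end{claim}

\begin{proof}
For $d=1$ this is~\eqref{boundary}. Otherwise write $T=(T_0,u)$, $X=\cD(C)_T$, and $h=f_{T_0}$. For $x\in X$ and $y\in Y$ we have $h_{ux}=F$ and $h_{uy}=G$. The separator $h_{xy}$ is adjacent to both, so by Lemma~\ref{sep} it equals $F$ or $G$.

Which alternative holds can be read off from the value of $h$ on any $(r+2)$-tuple of type $s$ or $s+1$ containing $x$ and $y$. Tuples of type $s+1$ have at least two entries in $X$, and tuples of type $s$ have at least two in $Y$. So the alternative depends neither on $x$ nor on $y$.

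Suppose that it is $F$. Then $h$ vanishes on tuples of type $s$. For $y,y'\in Y$, the separator $h_{yy'}$ therefore vanishes on the level $s$, and nowhere else since $m(h_{yy'})\le\beta$. It is adjacent to $G$, so it equals $G$. Thus $\cD(C)_{T_0v}=X$ holds exactly for $v\in Y$. If the alternative is $G$, it holds exactly for $v\in X$, by the same argument.

Let $\mathcal T=\{T':\cD(C)_{T'}=X\}$. We have shown that each line through $T$ meets $\mathcal T$ in $X$ or in $Y$. By Fubini's theorem, for almost every $T$ the same is true of almost all members of $\mathcal T$ obtained from $T$ by resampling some entries. Resampling the entries one at a time shows that $\mu(\mathcal T)>0$. It follows that $\mathcal T$ is a union of boxes whose factors are $X$ or $Y$. Let $j-s$ be the number of factors $X$ in one of them, and apply~\eqref{boundary} and symmetry.
\end{proof}

As the $H_n$ are not $\eps$-extremal, every split has $|j-pk|>1$. Call it \emph{low} if $j+1<pk$. If $(X,j)$ is a split of $C$, then $(Y,k-j)$ is a split of $\HH\setminus C$, and exactly one of the two is low.

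\begin{proof}[Proof of Lemma~\ref{component}]
Suppose first that there are no splits. By Claims~\ref{sym} and~\ref{split}, every $\cD(C)$ is $\varnothing$ or $\V^d$. Take $C$ of minimum measure with $\cD(C)=\V^d$. By Claims~\ref{hom} and~\ref{sym}, it exists, is symmetric, and satisfies~(i).

Otherwise choose a low split $(X,j)$ that maximises $\PP(\Bin(k,p)\le j)$. Let $C$ be the smallest closed set containing the tuples of type $j+1$. It is symmetric. A $d$-tuple $S$ of type $j-s+1$ lies in $\cD(C')$, for a closed set $C'$, exactly if $C'_S$ contains $\{|x|\ge s\}$. So if $C$ is partitioned into two closed sets, one of them, say $C'$, has such tuples in $\cD(C')=\cD(C'^\circ)$. The symmetric closed set $C'^\circ$ then meets the tuples of type $j+1$, and hence contains them all. This proves~(i).

Next we show that every split $(X',j')$ of this $C$ is low. Suppose that $j'>k\mu(X')+1$. By~(i), almost all $e\in C$ have more than $j'$ entries in $X'$. As $C$ contains the tuples of type $j+1$ with respect to $X$, exactly one of $X$ and $Y$ is contained in $X'$. If $X\subseteq X'$, then $j+1>j'>pk$, which is false. If $Y\subseteq X'$, then $k-j-1>j'$. In that case the low split $(Y',k-j')$ has $Y'\subseteq X$ and $k-j'>j$, contrary to the choice of $(X,j)$.

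\smallskip
We turn to~(ii). Let $\gamma$ be small, let $w$ be a counterexample, and put $W=\{w<\gamma\}$. Suppose that $\cD(C)\cap W^d$ is null. Replacing the entries of tuples in $\cD(C)$ one at a time by points of $W$, we find a non-null set of boundary tuples $T$ with $\cD(C)_T\cap W=\varnothing$. So $C$ has a low split $(X,j)$ with $W\subseteq Y$. The tuples of type $j+1$ show that $w\ge k/(j+1)$ on $X$. Hence $\E w\ge pk/(j+1)>1+\gamma$, a contradiction.

So we may apply Lemma~\ref{cover} to $f_S$ for some $S\in\cD(C)\cap W^d$ with $w(x)\ge k-d\gamma$ on $C_S$. We obtain a set $X$ such that $w$ is close to $\one_X/p$, and most $x$ of type $s$ lie in $C_S$ and have $w(x)<r+3/2$. This forces $k=r+1$, that is, $d=1$. A split would now have $j=s=pk$, so there are none, and $\cD(C)=\V$.

As $\gamma\to0$, all but a vanishing proportion of the points $v\in Y$ have $w(v)\to0$. A second application of Lemma~\ref{cover} shows that $\|f_v-F\|_1\to0$ for these points, where $F$ is defined by $X$. So for small $\gamma$, almost all $H_n$ are $\eps$-extremal with $j=s-1$. This contradiction proves~(ii).

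\smallskip
For~(iii), the degree condition shows that it suffices to find a non-null set of tuples $T\in\V^{d-1}$ with $\mu((\partial C)_T)>\beta$. If $C$ comes from a low split $(X,j)$, then $\partial C$ contains the tuples of types $j$ and $j+1$. The tuples $T$ of type $j-s+1$ exist, because $j+1<s+p(d-1)$, and they have $\mu((\partial C)_T)\ge2\beta$.

Finally, suppose that there are no splits and that $\mu((\partial C)_T)\le\beta$ for almost all $T$. For almost all $u$, Lemma~\ref{sep} applies to $f_{Tu}$ and $g=\one_{(\partial C)_T}-1$. So $f_{Tu}$ is non-constant and independent of $u$, which contradicts the symmetry of $f_T$.
\end{proof}

\section{Absorbing Path and Path Cover}\label{sec:abs}

We keep the notation of Section~\ref{sec:comp} and take $C$ from Lemma~\ref{component}. By repeated use of Jensen's inequality, a non-null subset of $\V^h$ contains a non-null set of \emph{boxes} $A_1\times\dots\times A_h$ whose sides have any prescribed finite size. The finite version of this fact is due to Erd\H os~\cite{Erdos}.

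Call $\cG\subseteq\V^{k-1}$ \emph{connectable} if for each large $L$ there is a $\zeta>0$ such that, for all $x,y\in\cG$, the walks from $x$ to $y$ with $L$ inner vertices have measure greater than $\zeta$.

\begin{lemma}[Connecting Lemma]\label{connect}
There are internal connectable sets $\cG_1\subseteq\cG_2\subseteq\cdots$ that cover almost all of $\partial C$.
\end{lemma}

\begin{proof}
Let $P_i$ be the orthogonal projection of $L^2(C)$ that averages over the $i$th coordinate. Resampling the coordinates $1,\dots,k$ in turn within $C$ leads from $e$ to some $e'$ such that $ee'$ is a walk. For $e\in C$, let $B$ be the set of $e'\in C$ for which the walks $eze'$ with $z\in\V^{km}$ have positive measure for some $m$.

For almost every $e$, the set $B$ is non-null, and a round of resampling almost never leaves it. So $P_1\cdots P_k\one_B\ge\one_B$, and comparing norms gives $P_i\one_B=\one_B$ for all $i$. Thus $B$ is closed, and $B=C$.

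Almost every $e\in C$ lies in a non-null set of boxes in $C$ with sides of size two, since otherwise the exceptions would contain such boxes. So every large $m$ works. Prolonging walks by random vertices at both ends, we see that for almost all $x,y\in\partial C$ and all large $L$, the walks from $x$ to $y$ with $L$ inner vertices have positive measure.

For large $L_0$ and small $\zeta_0$, all $x\in\partial C$ outside a set of arbitrarily small measure therefore have the following property. For three quarters of all $y\in\partial C$, the walks from $x$ to $y$ and from $y$ to $x$, with $L_0$ and with $L_0+1$ inner vertices, each have measure greater than $\zeta_0$. By concatenating walks, every non-null set of such tuples $x$ is connectable. So is the union of two connectable sets with non-null intersection. The lemma follows.
\end{proof}

An \emph{absorber} for a $k$-set $U$ is a tuple of disjoint paths avoiding $U$ whose vertices, together with $U$, can be partitioned into paths with the same pairs of ends. Its \emph{shape} lists the orders of its paths. The construction below combines those of~\cite{RRRSS,PRRS} with the chains of exchanges from~\cite{LM}.

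\begin{lemma}[Many Absorbers]\label{absorbers}
There is an $i$ such that, for almost all $n$, every $k$-set in $H_n$ has at least $n^h/i$ absorbers of one shape, with $h\le i$ vertices and with all ends in $\cG_i$.
\end{lemma}

\begin{proof}
Write $u\sim u'$ if $\HH_u\cap\HH_{u'}\cap\partial C$ is non-null. Boxes in this set give a non-null set of pairs $a,b\in\partial C$ such that both $aub$ and $au'b$ are paths.

Fix $v\in\V$. Let $A$ be the set of points that can be reached from $v$ by a non-null set of $\sim$-chains of some length. By Lemma~\ref{component}(iii), the closed set $\{e\in C:e_1\in A\}$ is non-null. So it equals $C$, and almost every $e\in C$ has all entries in $A$.

Given $U=\{v_1,\dots,v_k\}$, take a box in $C$ with sides $\{x_h,u_h,y_h\}$. Then $xy$ and $xuy$ are paths with the same ends. For every $h$, take a chain from $v_h$ to $u_h$, and for each of its steps $u'\sim u''$ take paths $au'b$ and $au''b$. The path $xy$ and the paths $au''b$ form an absorber, because they can be replaced by $xuy$ and the paths $au'b$.

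So every $U$ has a non-null set of absorbers of some shape with ends in some $\cG_i$. The sets of all $U$ for which a given $i$ works are internal and increase with $i$. They cover all $k$-sets, so one of them contains all $k$-sets.
\end{proof}

\begin{lemma}[Path Cover]\label{paths}
Let $A\subseteq\V$ be internal with $\mu(A)\le\gamma/k$, and let $\eta>0$. There is an $i$ such that, for every $M$ and almost all $n$, all but $\eta n$ vertices of $H_n-A$ can be covered by disjoint paths with at least $M$ vertices and with ends in $\cG_i$.
\end{lemma}

\begin{proof}
Choose internal symmetric sets $C_i\subseteq C-A$ with $\mu(C_i)\to\mu(C-A)$, all of whose $(k-1)$-subtuples lie in $\cG_i$. Apply the weak regularity lemma~\cite{Chung} to the corresponding $k$-graphs, with $\delta$ much smaller than $\eta$ and $1/i$. It partitions all but $\delta n$ vertices into $t$ clusters of equal size $m$, where $1/\delta\le t\le t_0(\delta)$. All but $\delta t^k$ of the $k$-sets of clusters are regular, which means that any subsets of these clusters span the number of crossing edges predicted by the density, up to $\delta m^k$. The regular $k$-sets of density at least $1/i$ form the reduced $k$-graph.

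Suppose that for some $i$ the reduced $k$-graph has a fractional matching of weight $(1-\eta/2)t/k$. Following its weights, we greedily remove boxes with sides of size $M$ while leaving $\eta m/4$ vertices in each cluster. Every box spans a path, so we are done.

Otherwise, duality gives functions $w_i\colon\V\setminus A\to[0,k]$ of average at most $1-\eta/2$, such that $w_i(e)\ge k$ on $C-A$ outside a set whose measure tends to $0$. A weak limit $w$ has $w(e)\ge k$ almost everywhere on $C-A$, and its essential infimum $\omega$ is less than $1$. The function $\min\{k,(w-\omega)/(1-\omega)\}$, extended by the value $k$ on $A$, contradicts Lemma~\ref{component}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stability}]
Take $i$ from Lemma~\ref{absorbers} and then a sufficiently small $\vartheta>0$. Choose a reservoir $\mathcal R\subseteq V(H_n)$ by including every vertex with probability $\vartheta^2$. By the Azuma--Hoeffding inequality we may assume that $|\mathcal R|\le2\vartheta^2n$ and that the following holds for every fixed $L$. Up to $o(n^L)$, a $\vartheta^{2L}$-fraction of the walks with given ends and $L$ inner vertices have all inner vertices in $\mathcal R$.

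For each shape with $h\le i$ vertices, select every $h$-tuple with probability $\vartheta n^{1-h}$. Discard the tuples that meet $\mathcal R$ or another selected tuple, and those that are not absorbers with ends in $\cG_i$. The expected number of intersecting pairs is $O(\vartheta^2n)$. By the inequalities of Chernoff and Markov, we obtain $O(\vartheta n)$ disjoint absorbers, at least $3\vartheta^2n$ of which serve any given $k$-set. Since $\cG_i$ is connectable, we can join their paths greedily outside $\mathcal R$. The resulting path $P_A$ has $O(\vartheta n)$ vertices. It can absorb any set of at most $3\vartheta^2n$ further vertices whose size is divisible by $k$.

Apply Lemma~\ref{paths} with $A=\mathcal R\cup V(P_A)$ and $\eta=\vartheta^2$, and then take $M$ large. We join $P_A$ and the at most $n/M$ paths to a cycle through $\mathcal R$. We choose the length of the last connection so that the number of uncovered vertices is divisible by $k$. Absorbing them gives a Hamiltonian cycle in $H_n$ for almost all $n$, a contradiction.
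\end{proof}

\section{Bridges}\label{sec:bridges}

Suppose that Proposition~\ref{extremal} fails. Then there is a sequence of non-Hamiltonian $k$-graphs $H$ satisfying~\eqref{degree} that are $o(1)$-extremal with the same $s$ and $j$. Asymptotic notation refers to this sequence. Interchanging $X$ and $Y$ if necessary, we may assume that $pk-1\le j\le pk$, and that $s\le\ell$ if $j=pk$. Since $pk=s+p(d-1)$, it follows that
\[
s-1\le j\le\min\{k-2,\,s+d-1\},
\]
and that $j=s-1$ only if $d=1$. Statements about type $j-1$ are void if $j=0$.

Let $\varrho_h(v)$ be the proportion of the $(k-1)$-sets of type $h$ that form an edge with $v$. The degree condition has the following consequences.
\begin{enumerate}
\item[(E1)] There are $o(n^k)$ non-edges of type $j\pm1$.
\item[(E2)] There are $\Omega(n^k)$ edges of type $j+2$.
\item[(E3)] Every vertex has $\varrho_j(v)+\varrho_{j+1}(v)=\Omega(1)$. If $j\ge s$, then also $\varrho_j(v)+\varrho_{j-1}(v)=\Omega(1)$.
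\end{enumerate}
To see this, note that the $r$-sets of type $s-1$, and likewise those of type $s$, are asymptotically as many as a $d$-set is allowed to miss. For (E1), average over the $d$-sets of type $j-s+1$ and, if $j\ge s$, over those of type $j-s$. For (E2), use type $j-s+1$ if $\ell\ge2$, and type $j$ if $\ell=1$, in which case $s=r=2$. For (E3), use the $d$-sets $T\cup\{v\}$, where $T$ has type $\min\{j-s+1,d-1\}$ for the first assertion and type $j-s$ for the second.

Fix a sufficiently small constant $c>0$. Implicit constants depend on $c$ only where this is indicated. We replace $X$ by $\{v:\varrho_j(v)\ge c\}$, which moves $o(n)$ vertices. Afterwards, all $x\in X$ and $y\in Y$ satisfy
\begin{equation}\label{vertices}
\varrho_j(x)\ge c/2,\qquad \varrho_j(y)\le2c,\qquad \varrho_{j+1}(y)\ge c,\qquad\text{and}\quad\varrho_{j-1}(y)\ge c\ \text{ if }j\ge s.
\end{equation}

Choose $\xi=o(1)$ with $\xi\ge1/n$ such that $\big||X|-pn\big|\le\xi n$ and at most $\xi n^k$ non-edges have type $j\pm1$. Put $\eta=\xi^{1/(4k)}$. A set of fewer than $k$ vertices is \emph{typical} if each of its subsets $U$ lies in at most $\sqrt\xi\,n^{k-|U|}$ non-edges of type $j\pm1$. Only $O(\sqrt\xi\,n^h)$ sets of size $h$ are atypical.

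Let $H^+$ be the largest family of edges of type $j+1$ in which every $(k-1)$-set has degree $0$ or more than $\eta n$. Define $H^-$ in the same way for type $j-1$. A $(k-1)$-set is \emph{red} if it lies in an edge of $H^+$, and \emph{blue} if it lies in an edge of $H^-$. Below, $x$ always denotes a vertex of $X$, and $y,y'$ denote vertices of $Y$.

\begin{dfn}
An edge $e$ of type $j$ is a \emph{bridge} if $e-y$ is red and $e-x$ is blue for some $x,y\in e$. It is a \emph{detour} if $e-y$ and $e-y'$ are red for two distinct $y,y'\in e$.
\end{dfn}

A \emph{pattern} is a cyclic word with $|X|$ letters $\mathsf X$ and $|Y|$ letters $\mathsf Y$. A \emph{window} consists of $k$ consecutive positions, and its type is its number of letters $\mathsf X$. It is \emph{special} if its type is not $j\pm1$. We place vertices only on positions with the matching letter.

We use the local lemma for permutations~\cite{LuSz,HS} in the following form. Choose some bijections uniformly and independently, and let each bad event prescribe some of their values. Two bad events are neighbours if they involve a common argument or a common value. If the neighbours of each bad event, including the event itself, have total probability at most $1/4$, then all bad events can be avoided.

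\begin{lemma}[Embedding Lemma]\label{embed}
Consider a pattern with $\Omega(n)$ windows of type $j+1$. Suppose that $o(n)$ disjoint paths of order between $k$ and $3k$, with typical ends, are placed on intervals more than $k$ apart. If every special window lies inside one of these intervals, then $H$ is Hamiltonian.
\end{lemma}

\begin{proof}
First we place each remaining atypical vertex $v$ inside a stretch of windows of type $j+1$, far from everything placed before. Such a stretch has period $k$. By~\eqref{vertices}, $v$ lies in $\Omega(cn^{k-1})$ edges of type $j+1$. Boxes in its link give $\Omega_c(n^{2k-2})$ paths $avb$ that fit the pattern. We choose one that has typical ends and avoids the $o(n)$ vertices used so far.

Now fill the free positions of each letter by a random bijection. A bad event prescribes values on the free positions of a window that make it a non-edge. The placed part of such a window is typical, so the bad events involving one position have total probability $O(\sqrt\xi)$.

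Consider the bad events involving a free, and hence typical, vertex. The completely free windows contribute $O(\sqrt\xi)$ in total. Each of the $o(n)$ other windows contributes $O(1/n)$. So the local lemma applies.
\end{proof}

Special windows that are at least $5k$ apart can be covered as follows. On a window of type $j$ between stretches of types $j-1$ and $j+1$ we place a bridge, with $x$ and $y$ on the outer positions. On a window of type $j$ inside a stretch of type $j+1$ we place a detour, with $y$ and $y'$ on the outer positions. We then add $k-1$ vertices on either side, using $H^+$ or $H^-$.

If $O(\xi n)$ disjoint bridges or detours are treated in this way, each extension has at least $(\eta n/2)^{k-1}$ choices. This exceeds the number of atypical $(k-1)$-tuples, so the ends can be made typical. Afterwards, by (E2), we can cover $o(n)$ windows of type $j+2$ by edges with typical ends.

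We modify a periodic stretch by \emph{moves}. A move interchanges two consecutive distinct letters, together with all their later copies in the stretch. Moving an $\mathsf X$ to the left raises the type of exactly one window by one. Moving it to the right lowers the type of exactly one window by one.

\begin{lemma}\label{nobridges}
There are no two disjoint bridges.
\end{lemma}

\begin{proof}
Suppose that there are, so that $j\ge1$. Let $w$ be a word of length $k-2$ and type $j-1$. The cyclic word $(w\mathsf{XX})^a(w\mathsf{YY})^b$ has a stretch of type $j+1$, a stretch of type $j-1$, and two windows of type $j$ between them.

In the first stretch, we can move each $\mathsf X$ of the period one step to the left, one after another, starting with an $\mathsf X$ preceded by a $\mathsf Y$. This shifts the remainder of the word by one position, so it amounts to removing one $\mathsf Y$. Similarly, moving each $\mathsf Y$ one step to the right amounts to adding one $\mathsf X$. Both operations need only a bounded part of the stretch and create only well separated windows of type $j+2$.

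As $j\le pk\le j+1$, there are integers $a=\Omega(n)$, $b=\Omega(\eta n)$, and $u,u'=\eta n+O(1)$ with
\[
|X|=(j+1)a+(j-1)b+u,\qquad |Y|=(k-j-1)a+(k-j+1)b-u'.
\]
Adding $u$ letters $\mathsf X$ and removing $u'$ letters $\mathsf Y$ gives a pattern to which Lemma~\ref{embed} applies, a contradiction.
\end{proof}

If $j=s-1$, then $d=1$ and $k=s+\ell$. In this case we put
\[
D=sn-k|X|=O(\xi n).
\]
For $s\ge2$ and $z\in X$, let $\sigma_0(z)$ and $\sigma_1(z)$ be the proportions of non-edges among the $k$-sets through $z$ of types $s-1$ and $s$, respectively.

\begin{lemma}\label{nodetours}
Let $j=s-1$.
\begin{enumerate}
\item[(a)] We have $D\ge1$, and there are no $D$ disjoint detours.
\item[(b)] Suppose that $s\ge2$, that $D\le s$, and that $z\in X$ satisfies $(s-1)\sigma_0(z)+k\sigma_1(z)\le1-\frac1{2s}$. Then $D=s$, and every detour contains $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
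Let $W_h$ be the word of period $k$ with the letters $\mathsf X$ at the positions $\lfloor(ik+h)/s\rfloor$, $i\in\mathbb Z$. If $k$ is odd, then $s$ and $k$ are coprime, and $W_{h+1}$ arises from $W_h$ by moving one $\mathsf X$ per period to the right. If $k$ is even, the words alternate, and either none or all of the letters $\mathsf X$ move. In the latter case they can be moved one at a time, in any order.

The word $W_D$ is $W_0$ shifted by $n$ positions and by $|X|$ letters $\mathsf X$. So performing the moves from $W_0$ to $W_D$ along the positions $0,\dots,n-1$ yields a pattern. There are $|D|$ moves, since the types of its windows add up to $sn-D$.

We may keep the moves far apart. If $D\le0$, all special windows then have type $j+2$. If $D\ge1$, they have type $j$ and can be covered by $D$ disjoint detours. Hence Lemma~\ref{embed} gives~(a).

For~(b), we may arrange that the first $\min\{D,s-1\}$ moves concern distinct letters of the period, none of them the $\mathsf X$ at the multiples of $k$. Perform these moves simultaneously, directly after one such $\mathsf X$, and place $z$ on that position. The resulting special windows all contain $z$ and have type $s-1$.

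Fill the $k-1$ positions on either side of $z$ at random. By the union bound, we obtain a path with typical ends with probability at least $\frac1{2s}-o(1)$. If $D<s$, there is no further special window. If $D=s$, there is one, and a detour avoiding $z$ could be placed on it beforehand. In both cases Lemma~\ref{embed} would give a Hamiltonian cycle.
\end{proof}

\section{Counting Non-edges}\label{sec:count}

In the next three lemmas, $H'$ is $H$ or $H-z$ for some vertex $z$, and $X$, $Y$, $H^\pm$, the colours, bridges, and detours are defined within $H'$. By the maximality of $H^\pm$, bridges and detours of $H'$ are also bridges and detours of $H$.

Let $L^\pm$ be the family of all $k$-sets of type $j\pm1$ outside $H^\pm$. We obtain $H^+$ from the edges of type $j+1$ by repeatedly deleting all edges through a $(k-1)$-set of degree at most $\eta n$. Each such set is not red, and so lies in $\Omega(n)$ members of $L^+$. The same holds for $H^-$. Therefore
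\begin{equation}\label{clean}
\text{only $O(\eta|L^\pm|)$ members of $L^\pm$ are edges.}
\end{equation}
In particular $|L^\pm|=o(n^k)$. So only $o(n^{k-1})$ of the $(k-1)$-sets of type $j$ are not red, and only $o(n^{k-1})$ of those of type $j-1$ are not blue. Moreover, every vertex lies in $o(n^{k-1})$ deleted edges.

Let $K^+$ consist of the edges $e$ of type $j$ for which no $e-y$ is red. Let $K^-$ consist of those for which no $e-x$ is blue. Every edge of type $j$ is a bridge or lies in $K^+\cup K^-$.

For $U\subseteq X$ with $|U|\le j$, let $g^+(U)$ be the density of $K^+$ among the $k$-sets of type $j$ containing $U$. Let $\lambda^+(U)$ be the density of $L^+$ among those of type $j+1$ containing $U$. Define $g^-(U)$ and $\lambda^-(U)$ for $U\subseteq Y$ symmetrically, and omit $U$ if it is empty.

\begin{lemma}[Expansion]\label{expand}
We have $\lambda^+(U)\ge g^+(U)$ and
\[
\lambda^+(U)-g^+(U)\ge\Omega(1)\cdot g^+(U)\big(1-g^+(U)-o(1)\big).
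\]
If $j\ge1$, the same holds for $\lambda^-$ and $g^-$.
\end{lemma}

\begin{proof}
Join each set $e\supseteq U$ of type $j$ to the sets $e-y+x$ of type $j+1$. This bipartite graph is biregular, and all neighbours of $K^+$ lie in $L^+$. For a random set of type $j+1$ containing $U$, let $\phi$ be the proportion of its neighbours that lie in $K^+$. A random walk $e_0,e_1,\dots$ started at a uniform set of type $j$ satisfies
\[
\PP(e_0\in K^+,\ e_2\notin K^+)=\E\,\phi(1-\phi)\le\E\,\one_{L^+}(1-\phi)=\lambda^+(U)-g^+(U).
\]
With probability $\Omega(1)$ we have $e_0\cap e_{2k}=U$, and given $e_0$ and this event, $e_{2k}$ is uniform among such sets. So $\PP(e_0\in K^+,\,e_{2k}\notin K^+)$ is at least $\Omega(1)\cdot g^+(U)(1-g^+(U)-o(1))$. By stationarity it is at most $k$ times the displayed probability.
\end{proof}

The next lemma yields the exact value of the threshold. Averaging over all $d$-sets of the critical types would not suffice, since the edges in $K^\pm$ may be concentrated on few of them. We therefore identify the sets responsible for these edges and avoid them.

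\begin{lemma}[Counting Lemma]\label{countA}
Let $j\ge s$, let $N=|V(H')|-d+1$, and let $H'$ have $\nu$ bridges. Then some $d$-set lies in at least $\tau(N)-O(\nu/n^d)$ non-edges of $H'$.
\end{lemma}

\begin{proof}
Put $i=j-s$, $A=|X|-i$, and $B=N-A$. A $d$-set of type $i+1$ lies in $u_1=\binom{A-1}{s-1}\binom B\ell$ sets of type $j$, and one of type $i$ lies in $u_0=\binom As\binom{B-1}{\ell-1}$. With $\Delta=A-pN=o(n)$, logarithmic differentiation gives
\begin{equation}\label{slope}
u_1=\tau(N)\Big(1-(1+o(1))\frac\Delta{pN}\Big),\qquad u_0=\tau(N)\Big(1+(1+o(1))\frac\Delta{qN}\Big).
\end{equation}
So there is a $\vartheta=p+o(1)$ with $\vartheta u_1+(1-\vartheta)u_0=\tau(N)$ exactly.

Choose a uniform $(d-1)$-set $T$ of type $i$. Extend it to a $d$-set $S$ by a uniform vertex, taken from $X$ with probability $\vartheta$ and from $Y$ otherwise. Then extend $S$ uniformly to a $k$-set $e$. For every $T$, the expected number of sets of type $j$ containing $S$ is $\tau(N)$. It therefore suffices to find an event $Q$ of probability $1-o(1)$, depending only on $T$, such that
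\begin{equation}\label{goal}
\PP(Q,\ e\in K^+\cup K^-)\le\PP(Q,\ e\text{ is a non-edge of type }j\pm1).
\end{equation}
The types $j$, $j+1$, and $j-1$ of $e$ have probabilities $\beta$, $\frac s{s+1}\beta$, and $\frac\ell{\ell+1}\beta$, up to $o(1)$. Given the type of $e$, the pair $(T,e)$ is uniform.

Put $g=g^++g^-=o(1)$ and $\lambda=\lambda^++\lambda^-$. If $g=0$ or $g=o(\lambda)$, then~\eqref{goal} holds for the sure event, by~\eqref{clean}. Passing to a subsequence, we may thus assume that $g>0$ and $\lambda=O(g)$.

Consider the intervals $[\eps^3,\eps)$ for $\eps=\eps_0,\eps_0^3,\eps_0^9,\dots$, where $\eps_0\to0$ and the number of intervals tends to infinity, both slowly. By the pigeonhole principle we find an $\eps=o(1)$ with $g=o(\eps^3)$ such that only $o(gn^k)$ members of $K^\pm$ contain a set $U$ with $\eps^3\le g^\pm(U)<\eps$. Call $U\subseteq X$ a \emph{core} if $g^+(U)\ge\eps$ and $g^+(U')<\eps^3$ for all proper subsets $U'$ of $U$. Define cores in $Y$ by means of $g^-$. Cores are non-empty, and they have two further properties.

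First, all but $o(gn^k)$ members of $K^+$ contain a core in $X$, and similarly for $K^-$. Indeed, let $U\subseteq X$ be a $j$-set with $g^+(U)<\eps$. The sets $e\cap Y$ with $U\subseteq e\in K^+$ form a family of density $g^+(U)$, and its shadow has density at most $\lambda^+(U)$. By Lov\'asz's form of the Kruskal--Katona theorem, $\binom th$ sets of size $h$, for real $t\ge h$, have a shadow of size at least $\binom t{h-1}$. Hence $g^+(U)=o(\lambda^+(U))$, and these sets $U$ account for $o(\lambda n^k)=o(gn^k)$ members of $K^+$. In every other member, take a minimal subset with $g^+\ge\eps$. By the choice of $\eps$, it is a core in all but $o(gn^k)$ cases.

Second, only $o(gn^k)$ of all $k$-sets contain two cores. Indeed, the supersets of a set $U'$ of a given size that are cores in $X$ have density at most $g^+(U')/\eps$. Two distinct cores in $X$ meet in a set $U'$ with $g^+(U')<\eps^3$. Averaging $g^+(U')^2/\eps^2\le\eps g^+(U')$ over these sets bounds the number of $k$-sets containing two cores in $X$ by $O(\eps gn^k)$. The same holds for $Y$, and $O(g^2\eps^{-2}n^k)$ sets contain one core of each kind.

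Let $Q$ be the event that $T$ contains no core. It fails with probability $O(g/\eps)=o(1)$. In the following sums, $U$ runs over the cores in $X$, and $u=|U|$. The two properties give
\begin{align}
\PP(Q,\ e\in K^+)&\le(\beta+o(1))\sum_Ug^+(U)\,\frac{\binom ju-\binom iu}{\binom{|X|}u}+o(g),\label{gain}\\
\PP(Q,\ e\in L^+)&\ge(\beta-o(1))\,\frac s{s+1}\sum_U\lambda^+(U)\,\frac{\binom{j+1}u-\binom iu}{\binom{|X|}u}-o(g).\label{loss}
\end{align}
Here the fractions are the probabilities that $U\subseteq e$ and $U\not\subseteq T$, given the type of $e$.

We compare the two sums term by term. The differences $\binom ju-\binom iu$ and $\binom{j+1}u-\binom iu$ are the sums of $\binom h{u-1}$ over the $s$ values $i\le h<j$ and over the $s+1$ values $i\le h\le j$, respectively. For $2\le u\le j$ the summand with $h=j$ is strictly the largest. Hence
\[
\frac s{s+1}\left[\binom{j+1}u-\binom iu\right]>\binom ju-\binom iu,
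\]
and also $\lambda^+(U)\ge g^+(U)$. For $u=1$ the two sides are equal. In that case~\eqref{vertices} gives $g^+(U)\le\lambda^+(U)\le1-c/3$, so $\lambda^+(U)\ge(1+\Omega(c))g^+(U)$ by Lemma~\ref{expand}.

Thus the main term of~\eqref{loss} exceeds that of~\eqref{gain} by a factor $1+\Omega(c)$. The same holds for $K^-$ and $L^-$, with $\ell$, $k-j$, and $d-1-i$ in place of $s$, $j$, and $i$. By the first property of cores, the main terms for $K^+$ and $K^-$ add up to $\Omega(g)$. By~\eqref{clean}, the probability that $e$ is an edge in $L^+\cup L^-$ is $o(g)$. This proves~\eqref{goal}.
\end{proof}

\begin{lemma}\label{countB}
Let $j=s-1$, and let $H'$ have $\nu$ bridges and detours in total. Then a vertex of $Y$ lies on average in at least
\[
\binom{|X|}{s-1}\binom{|Y|-1}\ell-O(\nu/n)
\]
non-edges of $H'$.
\end{lemma}

\begin{proof}
The product counts the sets of type $j$ through a vertex of $Y$. This vertex lies in asymptotically as many sets of type $j+1$, and, if $j\ge1$, in $\Omega(n^{k-1})$ sets of type $j-1$. An edge $e$ of type $j$ that is neither a bridge nor a detour lies in $K^+$, or it has exactly one red set $e-y$ and no blue set $e-x$. Let $K'$ be the family of edges of the second kind. Lemma~\ref{expand} gives $\lambda^+\ge(1+\Omega(1))g^+$. In view of~\eqref{clean}, and as $c$ is small, it suffices to show that
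\begin{equation}\label{Kprime}
|K'|=O\big(c^{1/k}(\lambda^++\lambda^-)n^k\big).
\end{equation}

There are $O((\lambda^++\lambda^-)n^{k-1})$ sets of size $k-1$ that have type $j$ and are not red, or have type $j-1$ and are not blue. As long as one of them lies in at least one and at most $c^{1/k}n$ members of $K'$, delete these members. If nothing remains, then~\eqref{Kprime} holds.

Suppose that some $e$ remains. Within the remaining family we can replace the vertices of $e\cap X$ one at a time. We can then replace original vertices of $e\cap Y$ as long as two of them are left. Each step has $\Omega(c^{1/k}n)$ choices. So some $y\in e$ has $\varrho_j(y)=\Omega(c^{1-1/k})$, which contradicts~\eqref{vertices}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{extremal}]
By Lemma~\ref{nobridges}, the bridges of $H$ form an intersecting family. If they have no common vertex, each of them contains one of at most $k^2$ pairs. So either $H-z$ has no bridge for some vertex $z$, or $H$ has $O(n^{k-2})$ bridges.

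Let $j\ge s$. In the first case, Lemma~\ref{countA} for $H-z$ gives a $d$-set in at least $\tau(n-d)$ non-edges. In the second case, the same lemma for $H$ gives a $d$-set in at least
\[
\tau(n-d+1)-O(n^{r-2})>\tau(n-d)
\]
non-edges. Both contradict~\eqref{degree}.

Now let $j=s-1$, and write $a=|X|$, $b=|Y|$, and $\tau=\tau(n-1)$. By Lemma~\ref{nodetours}(a), we have $D\ge1$, and fewer than $kD$ vertices meet all detours. A vertex $y$ lies in $O(cn^{k-1})$ edges of type $j$. A vertex $x$ lies in $o(n^{k-1})$ detours $e$ that are not bridges, since $e-x$ is not blue for them. So $O(cDn^{k-1})$ detours are not bridges.

Since $a=p(n-1)-(D-s)/k$, the computation in~\eqref{slope} gives
\begin{align*}
u'&=\binom{a-1}{s-1}\binom{b-1}\ell=\tau+(1+o(1))\frac\tau{sn}(D-s),\\
u&=\binom a{s-1}\binom{b-1}\ell=u'+(1+o(1))\frac\tau{sn}\,k(s-1).
\end{align*}
In particular, $u'=\tau$ if $D=s$.

Suppose that there are $O(cn^{k-1})$ bridges. Lemma~\ref{countB} for $H$, together with~\eqref{degree}, yields
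\[
D-s+k(s-1)\le O(cD).
\]
For small $c$ this forces $s=D=1$. But then there are no bridges and no detours. So the same lemma gives a vertex in at least $u=\tau$ non-edges, a contradiction.

In the remaining case all bridges contain a vertex $z$, which lies in $X$ by~\eqref{vertices}, and $s\ge2$. Apply Lemma~\ref{countB} to $H-z$. In addition, a vertex of $Y$ lies on average in at least
\[
\sigma_0(z)\binom{a-1}{s-2}\binom{b-1}\ell+\sigma_1(z)\binom{a-1}{s-1}\binom{b-1}{\ell-1}
\]
non-edges containing $z$. Comparing the total with $\tau$ gives
\[
D-s+k(s-1)\sigma_0(z)+ks\,\sigma_1(z)\le O(cD).
\]
Hence $D\le s$ and
\[
(s-1)\sigma_0(z)+k\sigma_1(z)\le\frac{s-D}s+O(c)\le1-\frac1{2s}.
\]
By Lemma~\ref{nodetours}(b), we have $D=s$, and $H-z$ has no detour. Lemma~\ref{countB} for $H-z$, now with $\nu=0$, gives a vertex in at least $u'=\tau$ non-edges. This contradicts~\eqref{degree}.
\end{proof}

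\section{Concluding Remarks}\label{sec:conc}

If $p(n-d)$ is not an integer, we have determined the threshold only up to $O(n^{r-1})$. With $N=n-d$, the construction of Example~\ref{example} gives a non-Hamiltonian $k$-graph in which no $d$-set lies in more than
\[
\min_{A\in\{\lfloor pN\rfloor,\lceil pN\rceil\}}\ \max\left\{\binom{A-1}{s-1}\binom{N-A}\ell,\ \binom As\binom{N-A-1}{\ell-1}\right\}
\]
non-edges. Is this optimal for every large $n$? By Theorem~\ref{stability}, the question only concerns extremal hypergraphs. The proof of Lemma~\ref{countA} does not decide it, because it needs the weight $\vartheta$ to be close to $p$.

Our argument uses $r\ge2$ in several places, for instance in (E2) and in the equality case of the Separation Lemma. It therefore does not cover the conjecture of Katona and Kierstead itself.

Finally, it would be interesting to find exact P\'osa- or Chv\'atal-type versions of Theorem~\ref{main}, in the spirit of~\cite{Sch,Zhang}, in which some $d$-sets may have smaller degree.

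\end{document}
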